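\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\trt}{\operatorname{tr}_2}
\newcommand{\hg}{\hat{\gamma}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Determining Critical First Order Terms]{Determining Critical First Order Terms\\ from an Arbitrary Part of the Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Dirichlet and Neumann measurements on an arbitrary open part of the boundary of a Lipschitz domain in $\R^3$ determine the magnetic field and the electric potential of a magnetic Schr\"odinger operator with complex potentials $W\in L^3$ and $V\in L^{3/2}$. These are the scale invariant classes, and no smallness is assumed. A convection term in $L^3$ is determined as well. In dimensions $n\geq4$ the same holds for first order terms in $L^p$, $p>2n-4$. The proofs use the continuation of a mixed Green kernel, an energy identity for an ultrahyperbolic equation, and Carleman weights built from the coefficients.
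\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^n$, $n\geq3$, be a bounded connected Lipschitz domain, and let $\Gamma$ be any nonempty open subset of $\partial\Omega$. Fix a finite exponent $p$ with
\begin{equation*}
p=3\ \text{ if } n=3,\qquad p>2n-4\ \text{ if } n\geq4,
\end{equation*}
and put $p_*=np/(n+p)$. Thus $p_*=3/2$ when $n=3$. We study two inverse problems in which both the inputs and the observations are confined to $\Gamma$. The first concerns the magnetic Schr\"odinger operator
\begin{equation*}
H_{W,V}=-(\nabla+iW)^2+V,\qquad W\in L^p(\Omega;\C^n),\quad V\in L^{p_*}(\Omega;\C).
\end{equation*}
If $0$ is not a Dirichlet eigenvalue, the Dirichlet-to-Neumann map (DN map) is given by
\begin{equation*}
\langle N_{W,V}f,f'\rangle=\int_\Omega(\nabla+iW)u\cdot(\nabla-iW)v+Vuv\,dx .
\end{equation*}
Here $u,v\in H^1(\Omega)$ have traces $f,f'$, and $H_{W,V}u=0$. We say that two DN maps \emph{agree on} $\Gamma$ if their pairings agree for all $f,f'\in H^{1/2}(\partial\Omega)$ supported in $\Gamma$.

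A function which is locally of the form $e^h$, with $h\in W^{1,p}$ complex valued, will be called a \emph{gauge}. Conjugation by a gauge which equals $1$ near $\Gamma$ changes $W$ but not the measurements. The main result says that $W$ is determined up to a gauge.

\begin{thm}\label{thm:magnetic}
Let $W_j\in L^p(\Omega;\C^n)$ and $V_j\in L^{p_*}(\Omega;\C)$, and suppose that $0$ is not a Dirichlet eigenvalue of $H_{W_j,V_j}$, $j=1,2$. If $N_{W_1,V_1}$ and $N_{W_2,V_2}$ agree on $\Gamma$, then $V_1=V_2$ and $W_2=W_1+ig^{-1}\nabla g$ in $\Omega$ for some gauge $g$. In particular $dW_1=dW_2$.
\end{thm}

The classes $W\in L^n$, $V\in L^{n/2}$ are invariant under scaling. They are the largest Lebesgue classes for which the form above is bounded on $H^1$, and unique continuation fails below them \cite{KT2}. Theorem \ref{thm:magnetic} reaches these classes for $n=3$, and it covers every larger exponent for $n=4$. The endpoint for $n=4$ and the range $n\leq p\leq2n-4$ for $n\geq5$ are not settled here.

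Partial data results for $H_{W,V}$ began with \cite{DKSU}, which followed \cite{BU,KSU}. Knudsen and Salo \cite{KS} treated H\"older continuous $W$, and their paper is the starting point of this one. See \cite{Chung,Selim} for later work, and \cite{CT} for $W=0$ and $V\in L^{n/2}$. In these results the measurement sets are dictated by a limiting Carleman weight. For full data, uniqueness was proved for smooth $W$ in \cite{NSU}, for bounded $W$ in \cite{KU}, and for small $W\in W^{s,3}(\R^3)$, $s>0$, in \cite{Haberman}. Conductivities in $W^{1,n}$ are treated with full data in \cite{Haberman2,CJLT2}.

Arbitrary sets $\Gamma$ have become accessible only recently. A local result in dimension three is given in \cite{UW}. The preprints \cite{OAI1,OAI2} determine a smooth metric, and a smooth unitary connection on a bundle of rank two, from one boundary patch. The same method is applied to smooth potentials in \cite{CJLT1}.

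We take the general scheme from \cite{OAI1,CJLT1}. The two Green functions are joined into a kernel $K(x,y)$ which solves one equation in $x$ and the other in $y$. This kernel is continued to thinner and thinner tubes around the diagonal, and its flux through small spheres transfers solutions of the first equation to solutions of the second. The main task is to control $K$ at the diagonal, which those papers do by spherical harmonic expansions and smoothness of the coefficients. None of their theorems is used below.

Our estimate at the diagonal has two ingredients. The first is that for any $\rho(x,y)$ with nonzero partial gradients, a suitable difference of the two equations is an ultrahyperbolic equation for which the level sets of $\rho$ are characteristic. A multiplier identity of Morawetz--Pestov type then gives a Carleman estimate which tolerates very irregular weights. The second is a choice of weights which have logarithmic wells where the coefficients concentrate. Fixed weights are known to be inadequate for first order terms in $L^n$, and adapted weights were used for unique continuation by Wolff \cite{Wolff} and by Koch and Tataru \cite{KT1}. Here the weights must also respect the geometry of arbitrarily thin tubes. We locate the wells by the covering argument from Rozenblum's eigenvalue bound \cite{Rozenblum}. The condition on $p$ makes their total mass small compared with the Carleman parameter.

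The second problem is the recovery of a convection term $W\in L^p(\Omega;\R^n)$. The Dirichlet problem for $-\Delta+2W\cdot\nabla$ is uniquely solvable by the maximum principle \cite{Trudinger}, and the DN map is given by
\begin{equation*}
\langle N_Wf,f'\rangle=\int_\Omega\nabla u\cdot\nabla v+2(W\cdot\nabla u)v\,dx .
\end{equation*}
In this case no gauge remains.

\begin{thm}\label{thm:convection}
Let $W_1,W_2\in L^p(\Omega;\R^n)$. If $N_{W_1}$ and $N_{W_2}$ agree on $\Gamma$, then $W_1=W_2$ in $\Omega$.
\end{thm}

In \cite{KS} this was proved for H\"older continuous $W$ with bounded divergence, using inputs on the whole boundary and observations near a front face. Full data results are given in \cite{CNS,Pohjola}.

Section 2 collects elementary facts, and Section 3 constructs the building blocks for the weights. The Carleman estimates are proved in Section 4. In Section 5 the kernel is continued up to the diagonal, and in Section 6 we bound its growth there. Sections 7 and 8 contain the proofs of the two theorems.

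\section{Preliminaries}

Since $\Omega$ is bounded we may assume $p\leq2n-3$. Put $\kappa=2n-p$ and $\mu=(4-\kappa)/8$. Then
\begin{equation*}
3\leq\kappa<4,\qquad \kappa\leq n\leq p,\qquad \kappa(1+\mu)<4 .
\end{equation*}
We write $A\lesssim B$ if $A\leq CB$ with $C$ independent of the large and small parameters in use. Transposes are taken in the bilinear pairing.

Let $\mathcal P$ be the class of operators
\begin{equation}\label{classP}
Pu=-\Delta u+A\cdot\nabla u+\dv(Bu)+Vu,\qquad A,B\in L^p,\quad V\in L^{p_*},
\end{equation}
with complex coefficients. It contains $H_{W,V}$ and is closed under transposition. Solutions are understood to be in $H^1_{\rm loc}$.

On a small ball the lower order part of $P$ has small norm from $W^{1,q}_0$ to $W^{-1,q}$ when $\frac n{n-1}<q<n$. Hence, if $Pu\in L^q_{\rm loc}$ for all $q<\infty$, then $u$ belongs to the algebra $\bigcap_{q<n}W^{1,q}_{\rm loc}$. By Trudinger's inequality this algebra contains all gauges. The operator $e^hPe^{-h}$ is again in $\mathcal P$, with coefficients
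\begin{equation}\label{gauge}
A+\nabla h,\qquad B+\nabla h,\qquad V-(\nabla h)^2-(A+B)\cdot\nabla h,
\end{equation}
and multiplication by $e^h$ maps solutions to solutions.

An operator $L=-\Delta+Z\cdot\nabla$ with $Z\in L^p$ is called a \emph{drift operator}.

\begin{lemma}\label{lem:normal}
If $P\in\mathcal P$, then near any point there is a gauge $e^h$ such that $Pe^h=0$ and $e^{-h}Pe^h$ is a drift operator.
\end{lemma}
\begin{proof}
We need $\Delta h=-(\nabla h)^2+(A+B)\cdot\nabla h+\dv B+V$. After dilating a small ball to the unit ball, the norms of $A$, $B$ and $V$ are as small as we like. Since $L^{p/2}\subseteq L^{p_*}\subseteq W^{-1,p}$, the contraction principle gives a solution in $W^{1,p}_0$.
\end{proof}

On small balls a drift operator is a small perturbation of $-\Delta\colon W^{2,q}\to L^q$ for $1<q<n$. Its solutions are therefore in $W^{2,q}_{\rm loc}$, hence continuous, and the usual scale invariant interior estimates hold. In particular, on concentric balls of small radii $s$ and $2s$,
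\begin{equation}\label{interior}
\|Z\cdot\nabla u\|_{L^2(B_s)}\lesssim\|Z\|_{L^n(B_s)}\big(s^{-2}\|u\|_{L^2(B_{2s})}+\|Lu\|_{L^2(B_{2s})}\big).
\end{equation}
A solution in a connected open set which vanishes on a nonempty open subset is zero \cite{Wolff}. By Lemma \ref{lem:normal} this holds for all $P\in\mathcal P$.

\begin{definition}
Let $L_1$ and $L_2$ be drift operators, with drifts $Z_1$ and $Z_2$, acting in $x$ and $y$ respectively. A function $K(x,y)\in L^2_{\rm loc}$ on an open subset of $\R^{2n}$ is a \emph{bisolution} if $L_1K(\,\cdot\,,y)=0$ for almost every $y$ and $L_2K(x,\,\cdot\,)=0$ for almost every $x$.
\end{definition}

On a product of balls, a bisolution lies in the Hilbert tensor product of the two spaces of $L^2$ solutions. It is therefore continuous and locally in $H^2\otimes H^2$. Unique continuation for bisolutions follows by using it in one variable at a time.

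\section{Functions subharmonic on planes}

For a real quadratic form $Q$, let $\trt Q$ be the minimum of $Q(\xi,\xi)+Q(\eta,\eta)$ over orthonormal pairs $\xi,\eta$. This is the sum of the two smallest eigenvalues, and it is superadditive in $Q$. If $D=(\ell^2+|x|^2)^{1/2}$, computing the radial and tangential second derivatives gives
\begin{equation}\label{kernels}
\trt(\log|x|)''=0,\qquad \trt(\log(\ell+D))''\geq\ell D^{-3},\qquad \trt(D^\mu)''\geq\mu^2D^{\mu-2}.
\end{equation}
The next lemma gives a function whose gradient is small, while $\trt$ of its Hessian is large on prescribed balls.

\begin{lemma}\label{lem:wells}
Let $0<s\leq R$, and let finitely many points $x_i$, radii $\ell_i\in[s,R]$ and numbers $a_i>0$ be given, with $E=\sum a_i^\kappa\leq1$. Put
\begin{equation*}
T(x)=(R/s)^\mu\sum_i a_i^2R\,(R+|x-x_i|)^{-3}.
\end{equation*}
There are smooth functions $\theta$ and $\Theta\geq0$ such that
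\begin{enumerate}
\item[(a)] $\Theta(x)\gtrsim a_i^2\ell_i^{-2}$ whenever $|x-x_i|\leq2n\ell_i$,
\item[(b)] $\trt\theta''\geq\mu^2\Theta-CT$,
\item[(c)] $R^{-2}|\theta|+R^{-1}|\nabla\theta|+|\nabla^2\theta|+s|\nabla^3\theta|+s|\nabla\Theta|\lesssim\Theta\lesssim(R/s)^2T$,
\item[(d)] $|\theta|\lesssim(R/s)^\mu\sum a_i^2$, \ $|\nabla\theta|\lesssim E^{1/2}s^{-1}$, \ and \ $\Theta\lesssim E^{1/2}s^{-2}+T$.
\end{enumerate}
The constants depend only on $n$ and $p$.
\end{lemma}
\begin{proof}
Divide the indices into classes in which $a_i\in[a,2a)$ and $\ell_i\in[\ell,2\ell)$, where $a$ and $\ell$ are powers of $2$. In each class select a maximal subset such that every dyadic cube of side $d\in[\ell,R]$ contains at most $(d/\ell)^2$ selected points. Let $D_i=(\ell_i^2+|x-x_i|^2)^{1/2}$, and let $\chi\in C_c^\infty(B(0,2))$ equal $1$ on $B(0,1)$. Summing over selected indices only, define
\begin{equation*}
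\theta=\sum a_i^2\ell_i^{-\mu}D_i^\mu\,\chi\Big(\frac{x-x_i}R\Big),\qquad
\Theta=\sum\frac{a_i^2\ell_i^{-\mu}D_i^{\mu-2}}{1+D_i^2/R^2}.
\end{equation*}
By maximality, every $x_i$ of a class lies in a dyadic cube of some side $d\in[\ell,R]$ which contains exactly $(d/\ell)^2$ selected points of that class. Near $x_i$ these contribute at least a constant times $a^2(d/\ell)^2\ell^{-\mu}d^{\mu-2}\geq a^2\ell^{-2}$ to $\Theta$. This proves (a).

The terms of $\theta''$ and $\Theta$ with $|x-x_i|\geq R$ add up to $O(T)$, so (b) follows from \eqref{kernels}. Part (c) and the first bound in (d) hold term by term.

In a given class, the number of selected points with $D_i\leq2^j\ell\lesssim R$ is at most $C\min(4^j,Ea^{-\kappa})$. The class therefore contributes at most
\begin{equation*}
C\frac{a^2}\ell\sum_{j\geq0}2^{j(\mu-1)}\min(4^j,Ea^{-\kappa})\lesssim E^{1/2}a^{2-\kappa(1+\mu)/2}\ell^{-1}
\end{equation*}
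to $\sum_{|x-x_i|\leq2R}a_i^2\ell_i^{-\mu}D_i^{\mu-1}$. The power of $a$ is positive, so we may sum over $a\leq1$ and $\ell\geq s/2$. This gives the rest of (d).
\end{proof}

\section{Carleman estimates}

We first prove an estimate in one variable, which will be used to continue bisolutions. A smooth real function $\psi$ is called a \emph{Carleman weight} on a set if at each point of the set $\nabla\psi\neq0$ and
\begin{equation*}
\psi''(\nu,\nu)+\psi''(\xi,\xi)>0\qquad\text{for }\nu=\nabla\psi/|\nabla\psi|\text{ and all unit vectors }\xi\perp\nu .
\end{equation*}
This is H\"ormander's bracket condition for the Laplacian, so it is invariant under M\"obius transformations.

\begin{prop}\label{prop:one}
Let $L$ be a drift operator, and let $\psi$ be a Carleman weight on the closure of a ball $B$. Then, as $\tau\to\infty$,
\begin{equation*}
\|e^{\tau\psi}u\|_{L^2}\leq e^{o(\tau)}\|e^{\tau\psi}Lu\|_{L^2}\qquad\text{uniformly for }u\in H^2_0(B).
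\end{equation*}
\end{prop}
\begin{proof}
Fix a small $\eps>0$. Put $s=(\eps\tau)^{-1}$, $\delta=\eps\tau^{-1/2}$ and $Z^\flat=Z1_{\{|Z|>\delta/s\}}$. Apply Lemma \ref{lem:wells}, with $R=1$ and $\ell_i=s$, to the centers of those cubes $Q$ in a grid of side $s$ for which $a_Q=\|Z^\flat\|_{L^n(Q)}$ exceeds $\delta$. Since $\kappa+p=2n$,
\begin{equation*}
E\leq\delta^{\kappa-n}(\delta/s)^{n-p}\|Z^\flat\|_{L^p}^p=C_\eps\|Z^\flat\|_{L^p}^p\to0 .
\end{equation*}
Moreover $|\theta|+T\lesssim\tau^\mu\delta^{2-\kappa}E=o(\tau)$.

Let $\rho=\psi+\eps^{-3}\theta/\tau$ and $\gamma=1+\eps^{-3}\Theta/\tau$. Then $\rho\to\psi$ in $C^1$. For large $\tau$, with $\nu=\nabla\rho/|\nabla\rho|$, unit vectors $\xi\perp\nu$, and constants independent of $\eps$, the lemma gives
\begin{gather*}
\rho''(\nu,\nu)+\rho''(\xi,\xi)\gtrsim\gamma\gtrsim|\rho''|,\qquad|\rho'''|+|\nabla\gamma|+\gamma^2\lesssim\eps\tau\gamma,\\
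\tau\|Z\|^2_{L^n(B(x,s))}\lesssim\eps\gamma(x).
\end{gather*}

Let $u$ be real. Put $v=e^{\tau\rho}u$, $\alpha=|\nabla\rho|^{-2}$, $c=\frac12\alpha\Delta\rho$ and $Nv=\alpha\nabla\rho\cdot\nabla v+cv$. Then
\begin{equation*}
F:=e^{\tau\rho}\Delta u=\Delta v+\tau^2\alpha^{-1}v-2\tau\alpha^{-1}Nv .
\end{equation*}
If $\nabla'v$ is the part of $\nabla v$ orthogonal to $\nu$, integration by parts gives
\begin{equation*}
-\int F\,Nv=\int2\tau\alpha^{-1}(Nv)^2+\alpha\big(\rho''(\nabla'v,\nabla'v)+|\nabla'v|^2\rho''(\nu,\nu)\big)+v\nabla c\cdot\nabla v .
\end{equation*}
Write $J=\int\gamma(\tau^2v^2+|\nabla v|^2)$. Since $|\nabla c|\lesssim\eps\tau\gamma$, we get
\begin{equation*}
\int\tau(Nv)^2+\gamma|\nabla'v|^2\lesssim\tau^{-1}\|F\|^2+\eps J .
\end{equation*}
As $\gamma\lesssim\eps\tau$, the same bound holds for $\int\gamma|\nabla v|^2$. Multiplying $F$ by $\gamma v$ and integrating, we obtain it also for $\tau^2\int\gamma v^2$. Thus $\tau^3\int\gamma|v|^2\lesssim\|F\|^2$ if $\eps$ is small, and this extends to complex $u$. Finally, \eqref{interior} on balls of radius $1/\tau$ gives
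\begin{equation*}
\|e^{\tau\rho}Z\cdot\nabla u\|^2\lesssim\eps\tau^3\int\gamma|v|^2+\|e^{\tau\rho}Lu\|^2 .
\end{equation*}
We absorb the first term and use $\tau(\rho-\psi)=o(\tau)$.
\end{proof}

Next comes the estimate near the diagonal. Write $w=x-y$, $r=|w|$ and $e=w/r$. Let $f(z,r)$ and $\gamma(z,r)>0$ be smooth real functions. For such functions $\nabla$ acts in $z$, and $\partial=r\partial_r$. Put
\begin{equation}\label{rho}
\rho=\log r+f(x,r)+f(y,r),\qquad\gamma_1=\gamma(x,r),\quad\gamma_2=\gamma(y,r),\quad\hg=\gamma_1+\gamma_2 .
\end{equation}
Let $M\geq3/2$, $C_0\geq1$ and $\eps>0$. We assume that the following hold on an open set $\mathcal O\subseteq\{x\neq y\}$, for some function $\sigma(x,y)\geq0$ and for both $z=x$ and $z=y$:
\begin{enumerate}
\item[(W1)] $r^2\trt\nabla^2f\geq\gamma$ \ and \ $r^2|\nabla^2f|\leq\sigma^2+C_0\gamma$.
\item[(W2)] $r|\nabla f|+\sum_{k=1}^3|\partial^kf|\leq\sigma$ \ and \\ $r|\nabla f(x,r)-\nabla f(y,r)|+\sum_{k=1}^2r|\partial^k\nabla f|\leq\sigma^2$.
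\item[(W3)] $\sigma\leq\eps$, \ $\sigma^3\leq\eps\hg$ \ and \ $\hg\leq\eps M$.
\item[(W4)] $r^3|\nabla^3f|+r^2|\partial\nabla^2f|\leq\eps M\gamma$ \ and \ $r|\nabla\gamma|+|\partial\gamma|\leq(2+\eps M)\gamma$.
\item[(W5)] Either $M\geq1/\eps$, or $M^2\hg\leq r^2|\nabla f|^2$ throughout $\mathcal O$.
\end{enumerate}
The weight will be $\omega=\omega(\rho)$, where $\omega$ is a positive function on $\R$ with
\begin{equation}\label{omega}
M\omega\leq\omega'\leq C_0M\omega .
\end{equation}
Choose $\beta\in C_c^\infty((\frac12,2))$ with $\sum_k\beta(2^kr)^2=1$. For a function $K$, define $F_k\geq0$ by
\begin{equation*}
F_k(x)^2=\int\beta(2^kr)^2\,\omega\,r^{-2}|K(x,y)|^2\,dy ,
\end{equation*}
and define $\tilde F_k(y)$ in the same way by integrating in $x$.

\begin{prop}\label{prop:flat}
If $\eps=\eps(n,C_0)$ is small enough, then every $K\in H^2$ with compact support in $\mathcal O$ satisfies
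\begin{multline}\label{flat}
M^2\iint\omega\hg r^{-4}|K|^2+\sum_k\big(\|\nabla F_k\|_{L^2}^2+\|\nabla\tilde F_k\|_{L^2}^2\big)\\
\lesssim\frac1M\iint\omega\big(|\Delta_xK|^2+|\Delta_yK|^2\big).
\end{multline}
The constant depends only on $n$ and $C_0$.
\end{prop}
\begin{proof}
We may take $K$ real. Put
\begin{gather*}
u=r^{n-2}K,\qquad dm=r^{-2n}\,dx\,dy,\\
U=r(|\nabla_xu|+|\nabla_yu|),\qquad\mathcal S=r^n(|\Delta_xK|+|\Delta_yK|).
\end{gather*}
The right side of \eqref{flat} is comparable to $I=M^{-1}\int\omega\mathcal S^2\,dm$. The hypotheses are dilation invariant, so we state pointwise computations at a point where $r=1$. There
\begin{equation*}
\zeta_1:=\nabla_x\rho=\lambda e+a,\qquad\zeta_2:=\nabla_y\rho=-\lambda e+b,
\end{equation*}
where $a=\nabla f(x,r)$, $b=\nabla f(y,r)$ and $\lambda=1+\partial f(x,r)+\partial f(y,r)$. Let $\alpha_j=|\zeta_j|^{-2}$, and let $\mathsf R=1-2e\otimes e$.

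\medskip\noindent\emph{Step 1}.
Consider the indefinite metric $G=|\zeta_1|^2dx^2-|\zeta_2|^2dy^2$. The $G$-gradients of $\rho$ and $u$ are
\begin{equation*}
X=(\alpha_1\zeta_1,-\alpha_2\zeta_2),\qquad\mathbf v=(\alpha_1\nabla_xu,-\alpha_2\nabla_yu).
\end{equation*}
Note that $X\rho=0$ and $\mathbf v\rho=Xu$. Let $\Box u=\dv_m\mathbf v$ and $c=\frac12\dv_mX$, and let $\mathcal H$ be the covariant Hessian of $\rho$ with respect to $G$. Integrating the divergence of $\omega[(Xu+cu)\mathbf v-\frac12G(\mathbf v,\mathbf v)X]$ gives
\begin{equation}\label{identity}
-\int\omega\,\Box u\,(Xu+cu)\,dm=\int\omega'Xu\,(Xu+cu)+\omega\big(\mathcal H(\mathbf v,\mathbf v)+u\,\mathbf vc\big)\,dm .
\end{equation}

\medskip\noindent\emph{Step 2}.
Since $r^{2-n}$ is harmonic in each variable,
\begin{multline*}
\Box u=r^{n-2}(\alpha_1\Delta_xK-\alpha_2\Delta_yK)\\
+\alpha_1\nabla_x\log(\alpha_1r^{-4})\cdot\nabla_xu-\alpha_2\nabla_y\log(\alpha_2r^{-4})\cdot\nabla_yu .
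\end{multline*}
We have
\begin{equation*}
\nabla_x\log(\alpha_1r^{-4})=-2\big((1+\partial\lambda)e+a\big)+O(\sigma^2+\hg)=-2\lambda_1\zeta_1+O(\sigma^2+\hg),
\end{equation*}
where $\lambda_1=(1+\partial\lambda)/\lambda=1+O(\sigma)$. In the same way $\nabla_y\log(\alpha_2r^{-4})=-2\lambda_1\zeta_2+O(\sigma^2+\hg)$. Hence
\begin{equation}\label{box}
\Box u=-2\lambda_1Xu+O\big(\mathcal S+(\sigma^2+\hg)U\big).
\end{equation}

Up to terms which are at least quadratic in $\lambda-1$ and $r\nabla f$, the field $X$ equals
\begin{equation*}
(2-\lambda)(w,w)+\big(r^2\mathsf R\nabla f(x,r),\,-r^2\mathsf R\nabla f(y,r)\big).
\end{equation*}
For a constant vector $a$, the fields $(w,w)$, $(r^2\mathsf Ra,0)$ and $(0,r^2\mathsf Ra)$ are divergence free for $dm$. Also, $(w,w)$ annihilates $r$. So $c$ is a sum of terms, each of which is a smooth function of $(e,\lambda,r\nabla f)$ multiplied by $r^2\nabla^2f$, by $r\partial\nabla f$, or by two of the factors $r\nabla f$, $\partial f$, $\partial^2f$.

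The operator $\nabla_x+\nabla_y$ annihilates $e$ and $r$. Condition (W5) implies $\hg\leq\sigma^2+\eps M\hg$. We obtain
\begin{equation}\label{cbounds}
\begin{gathered}
c^2\lesssim(\sigma^2+\hg)^2\lesssim\eps M\hg,\\
|\nabla_xc|\lesssim\sigma^2+\eps M\hg,\qquad|(\nabla_x+\nabla_y)c|\lesssim\eps M\hg .
\end{gathered}
\end{equation}

\medskip\noindent\emph{Step 3}.
We estimate $\mathcal H$. Denote by $\rho''$ the Euclidean Hessian, and by $D$ differentiation of the coefficients of $G$. Then
\begin{equation*}
\mathcal H(\mathbf a,\mathbf b)=\rho''(\mathbf a,\mathbf b)-\tfrac12\big[(D_{\mathbf a}G)(\mathbf b,X)+(D_{\mathbf b}G)(\mathbf a,X)-(D_XG)(\mathbf a,\mathbf b)\big].
\end{equation*}
Let $\Pi_j$ be the orthogonal projection onto $\zeta_j^\perp$, and put
\begin{equation*}
\mathbf n=(\alpha_1\zeta_1,\alpha_2\zeta_2),\qquad\mathbf v_0=(\xi,\eta)=(\alpha_1\Pi_1\nabla_xu,-\alpha_2\Pi_2\nabla_yu).
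\end{equation*}
Then $\mathbf v=\mathbf v_0+\frac12(Xu)\mathbf n$ modulo $X$, and $\mathcal H(X,\,\cdot\,)=0$ because $G(X,X)=0$. The formula for $\mathcal H$ gives
\begin{gather*}
\mathcal H(\mathbf v_0,\mathbf n)=0,\qquad\mathcal H(\mathbf n,\mathbf n)=\rho''(X,X)-\rho''(\mathbf n,\mathbf n)=4+O(\sigma),\\
\mathcal H(\mathbf v_0,\mathbf v_0)=\rho''(\mathbf v_0,\mathbf v_0)+|\xi|^2\rho''((\zeta_1,0),X)-|\eta|^2\rho''((0,\zeta_2),X).
\end{gather*}
In the last expression we split $\rho''$ into three parts.

The first part is $\nabla^2f(x,r)\oplus\nabla^2f(y,r)$. By (W1) it contributes at least $\gamma_1|\xi|^2+\gamma_2|\eta|^2$.

The second part is $\lambda(\log r)''$, where $(\log r)''(\mathbf v_0,\mathbf v_0)=\mathsf R(\xi-\eta)\cdot(\xi-\eta)$. Put
\begin{equation*}
\nu_1=\frac{\zeta_1}{|\zeta_1|},\qquad\nu_2=-\frac{\zeta_2}{|\zeta_2|},\qquad\tau=\frac{|\zeta_1|}{|\zeta_2|},\qquad Y=\tau^{1/2}\xi-\tau^{-1/2}\eta .
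\end{equation*}
A prime on a vector will denote the component orthogonal to $e$. The contribution of the second part is $\lambda$ times
\begin{multline*}
\mathsf R(\xi-\eta)\cdot(\xi-\eta)+|\xi|^2(\mathsf R\nu_1\cdot\nu_1-\tau\,\mathsf R\nu_1\cdot\nu_2)\\
+|\eta|^2(\mathsf R\nu_2\cdot\nu_2-\tau^{-1}\mathsf R\nu_1\cdot\nu_2).
\end{multline*}
Here $\mathsf R\nu_j\cdot\nu_j=-1+2|\nu_j'|^2$. Since $|a-b|\leq\sigma^2$, we also have $-\mathsf R\nu_1\cdot\nu_2=1-\frac12|\mathsf R\nu_1+\nu_2|^2=1+O(\sigma^4)$. The expression therefore equals
\begin{equation*}
|Y'|^2-(e\cdot\xi-e\cdot\eta)^2+2|\nu_1'|^2|\xi|^2+2|\nu_2'|^2|\eta|^2+O(\sigma^3U^2).
\end{equation*}
As $\xi\perp\nu_1$ and $\eta\perp\nu_2$, we have $|e\cdot\xi|\leq|\nu_1'||\xi|$ and $|e\cdot\eta|\leq|\nu_2'||\eta|$. So the expression is at least $|Y'|^2-C\sigma^3U^2$.

The third part is $(\partial\lambda)\,dr^2+2\,dr\,(\partial a\cdot dx+\partial b\cdot dy)$. Since $dr(\mathbf v_0)=O(\sigma U)$ and $dr(X)=O(\sigma)$, it contributes
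\begin{equation*}
O(\sigma^2)(|\xi|^2-|\eta|^2)+O(\sigma^3U^2)=O(\sigma^2|Y'|U+\sigma^3U^2).
\end{equation*}
Altogether,
\begin{equation}\label{hessian}
\mathcal H(\mathbf v,\mathbf v)\geq(1-C\sigma)(Xu)^2+\tfrac12|Y'|^2+\gamma_1|\xi|^2+\gamma_2|\eta|^2-C\sigma^3U^2 .
\end{equation}

\medskip\noindent\emph{Step 4}.
Define a linear map $S$ by $S(\alpha_1\zeta_1)=-\alpha_2\zeta_2$ and $S\Pi_1v=\tau\Pi_2v$ for $v\perp e$. Put $H_v=v\cdot\nabla_x+Sv\cdot\nabla_y$, and let $|Hu|=\sup_{|v|=1}|H_vu|$. Then $H_v\rho=0$ for all $v$. Since $H_{\alpha_1\zeta_1}=X$, and $Y\cdot v=\alpha_1\tau^{1/2}H_{\Pi_1v}u$ for $v\perp e$, we have
\begin{equation*}
|Hu|\lesssim|Xu|+|Y'|,\qquad|\alpha_1\nabla_xu+\alpha_2\nabla_yu|\lesssim|Hu|+\sigma U .
\end{equation*}
With \eqref{cbounds} this gives $|\mathbf vc|\lesssim\sigma^2|Hu|+\eps M\hg U$.

Now insert \eqref{box}--\eqref{hessian} in \eqref{identity}. The coefficient of $\omega(Xu)^2$ is at least $M-1-C\eps\geq M/4$. By the Cauchy--Schwarz inequality,
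\begin{equation}\label{main}
\int\omega\Big(M(Xu)^2+r^2|Hu|^2+\gamma_1r^2|\Pi_1\nabla_xu|^2+\gamma_2r^2|\Pi_2\nabla_yu|^2\Big)dm\lesssim I+\eps J,
\end{equation}
where $J=\int\omega\hg(M^2u^2+U^2)\,dm$.

\medskip\noindent\emph{Step 5}.
Let $q=\nabla f(x,r)+\nabla f(y,r)$. Expanding the definition of $S$, we find that up to quadratic terms
\begin{equation*}
Sv=v+(q\cdot w)v+(q\cdot v)w-(v\cdot w)q .
\end{equation*}
Let $d\tilde m=\omega r^2\,dm$. For a constant unit vector $v$ it follows that
\begin{equation}\label{divH}
H_v\log r=-q\cdot v+O(\sigma^2),\qquad\dv_{\tilde m}H_v=(n-2)\,q\cdot v+O(\sigma^2+\hg).
\end{equation}
Take instead $v=\nabla f(x,r)$. Since $\Delta f\geq0$ by (W1), we get $\dv_{\tilde m}H_v\geq2(n-2)|\nabla f(x,r)|^2-C\eps\hg$. Integrating the divergence of $u^2H_v$ and using \eqref{main} gives the Hardy inequality
\begin{equation}\label{hardy}
\int\omega r^2|\nabla f(x,r)|^2u^2\,dm\lesssim I+\eps J .
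\end{equation}
By symmetry the same holds with $\nabla f(y,r)$.

\medskip\noindent\emph{Step 6}.
We claim that $J\lesssim I$. Note that $r^2|\Delta_xu|\lesssim\mathcal S+r|\nabla_xu|$, and similarly in $y$. Multiplying $\Delta_xu+\Delta_yu$ by $\omega\hg r^2u$ and integrating gives
\begin{equation*}
J\lesssim I+M^2\int\omega\hg u^2\,dm .
\end{equation*}
In the second case of (W5) the claim now follows from \eqref{hardy}.

Suppose that $M\geq1/\eps$. Let $h=\omega\gamma_1r^{-2n}$ and $N=\alpha_1\zeta_1\cdot\nabla_x$. Then $\nabla_x\log h=(\omega'/\omega)\zeta_1+O(\eps M)$, and the coefficients of $N$ have derivatives $O(\eps M)$. Multiplying $r^2\Delta_xu$ by $hNu$ and integrating by parts, we get the Rellich estimate
\begin{equation*}
\iint h\frac{\omega'}\omega r^2\big(|\nu_1\cdot\nabla_xu|^2-|\Pi_1\nabla_xu|^2\big)\lesssim\iint h\big(\eps Mr^2|\nabla_xu|^2+\mathcal S\,r|\nabla_xu|\big).
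\end{equation*}
Together with \eqref{main} this shows $\iint hr^2|\nabla_xu|^2\lesssim I+\eps J$. Integrating the divergence of $hu^2N$ gives $M^2\iint hu^2\lesssim\iint h(Nu)^2$. The same argument applies with $\gamma_2$ and $y$. Thus $J\lesssim I+\eps J$, and the claim follows.

This bounds the first term in \eqref{flat}. Next, $v\cdot\nabla(F_k^2)$ is the integral in $y$ of the Euclidean divergence of $\omega r^{2-2n}\beta(2^kr)^2u^2H_v$. By \eqref{divH} and the Cauchy--Schwarz inequality,
\begin{equation*}
\sum_k\|\nabla F_k\|^2\lesssim\int\omega\Big(r^2|Hu|^2+\big(r^2|q|^2+(\sigma^2+\hg)^2\big)u^2\Big)dm\lesssim I .
\end{equation*}
The bound for $\tilde F_k$ follows by symmetry.
\end{proof}

We now choose $f$ so that the drifts can be absorbed. From now on
\begin{equation*}
\varphi(z)=\tfrac12|z|^2-z_n,\qquad\rho_t=\log r+t\varphi(x)+t\varphi(y).
\end{equation*}

\begin{prop}\label{prop:two}
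For every $C_0$ there are $\eps_0,t_0,M_0>0$ with the following property. Let $B\subseteq B(0,\frac14)$ be a ball with $\|Z_j\|_{L^p(B)}\leq\eps_0$ for $j=1,2$. Let $t\geq t_0$, and let either $M=3/2$ or $M\geq M_0$. Then there is a smooth function $\rho$ on $\mathcal O=\{x,y\in B:0<r<2t^{-3}\}$ with
\begin{equation*}
|\rho-\rho_t|\leq M^{-\mu}|\log r|,\qquad\rho=\rho_t\ \text{ if }M=3/2,
\end{equation*}
such that
\begin{equation}\label{two}
\iint\omega(\rho)\,r^{-2}|K|^2\lesssim\iint\omega(\rho)\big(|L_1K|^2+|L_2K|^2\big)
\end{equation}
for all $\omega$ satisfying \eqref{omega} and all $K\in H^2$ with compact support in $\mathcal O$.
\end{prop}
\begin{proof}
We may enlarge $C_0$ by an amount depending on $n$ and $p$. Let $\eps$ be as in Proposition \ref{prop:flat}. Put $Z=(|Z_1|+|Z_2|)1_B$ and $s_k=C_12^{-k}/M$, where $C_1\geq1$ is to be chosen, and let
\begin{equation*}
z_k(x)=s_k^{-1}\|Z\|_{L^n(B(x,s_k))}.
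\end{equation*}
The weight varies by a bounded factor on balls of radius $r/(10M)$. Applying \eqref{interior} on such balls, we see that replacing the Laplacians in \eqref{flat} by $L_1$ and $L_2$ costs
\begin{equation}\label{cost}
CC_1^2M\sum_k\int z_k^2\,(F_k^2+\tilde F_k^2).
\end{equation}
It is enough to absorb this in the left side of \eqref{flat}, with a weight for which $\gamma\geq r^2t$.

If $M=3/2$, take $C_1=1$, $f=t\varphi$, $\gamma=r^2t$ and $\sigma=2rt$. Then (W1)--(W5) hold for large $t$. Since $\|z_k\|_{L^n}\lesssim\eps_0$, the Sobolev inequality absorbs \eqref{cost}.

Now let $M$ be large. We choose constants in the following order: $C_1$ large, $\eps_1$ small, $C_2$ large, and finally $\eps_0$ small and $t_0,M_0$ large.

\medskip\noindent\emph{Step 1}.
Put $\delta=\eps_1M^{-1/2}$ and $Z^\flat=Z1_{\{Z>M^{1/2}\}}$. If $\|Z^\flat\|_{L^n}>\delta$, the Besicovitch theorem gives a cover of $B$ by balls $B_j=B(x_j,\ell_j)$, $1\leq j\leq N$, of bounded overlap, with $\ell_j\leq1$ and $\|Z^\flat\|_{L^n(B_j)}=\delta$. Otherwise put $N=0$. In both cases, since $\kappa+p=2n$,
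\begin{equation}\label{count}
E:=\delta^\kappa N\lesssim\delta^{\kappa-n}M^{(n-p)/2}\|Z\|_{L^p}^p\lesssim\eps_1^{\kappa-n}\eps_0^p .
\end{equation}
Thus $E$ can be made as small as we like, uniformly in $M$.

Fix $k$, and take a grid of cubes $Q$ of side $s_k$. Let $N_Q$ be the number of $x_j\in Q$ with $\ell_j<s_k$, and put $a_Q=\delta N_Q^{1/n}$. We claim that for $F\in H^1(\R^n)$,
\begin{equation}\label{rozenblum}
\int z_k^2F^2\lesssim\delta^2\int|\nabla F|^2+\int\Big(M+\sum_{\ell_j\geq s_k}\frac{\delta^2}{\ell_j^2}1_{B(x_j,\ell_j+s_k)}+\sum_Q\frac{a_Q^2}{s_k^2}1_{3Q}\Big)F^2 .
\end{equation}
The bounded part of $Z$ gives the term $M$, and the balls with $\ell_j<s_k$ give the last sum. If $\ell_j\geq s_k$, the function $s_k^{-1}\|Z^\flat1_{B_j}\|_{L^n(B(\,\cdot\,,s_k))}$ has $L^n$ norm $C\delta$ and is supported in $B(x_j,\ell_j+s_k)$. We use the Sobolev inequality on that ball.

These enlarged balls still have bounded overlap, because each such $B_j$ meeting $B(x,s_k)$ contains a ball of radius $s_k$ inside $B(x,3s_k)$. This proves \eqref{rozenblum}. When $N=0$ we use the Sobolev inequality on $\R^n$ instead.

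\medskip\noindent\emph{Step 2}.
Apply Lemma \ref{lem:wells} with $s=s_k$ and $R=2^{-k}$ to two kinds of data together: the triples $(x_j,\ell_j,\delta)$ with $s_k\leq\ell_j\leq2^{-k}$, and the centers of the cubes with $N_Q>0$, with radius $s_k$ and number $a_Q$. The sum of the $\kappa$th powers is at most $E$. Call the resulting functions $\theta_k$, $\Theta_k$ and $T_k$.

Let $b_k(r)=b(2^kr)^9$, where $b\in C_c^\infty((\frac14,4))$ is nonnegative and equals $1$ on $[\frac12,2]$. Put
\begin{equation*}
\lambda_j=\ell_j+r,\qquad D_j=(\lambda_j^2+|z-x_j|^2)^{1/2},\qquad\nu=C_2^2M^{\mu-1}\delta^2,
\end{equation*}
and define
\begin{align*}
f(z,r)&=t\varphi(z)+\nu\sum_j\log(\lambda_j+D_j)+\frac{C_2}M\sum_kb_k(r)\theta_k(z),\\
\gamma(z,r)&=r^2\Big(t+\frac\nu2\sum_j\lambda_jD_j^{-3}+\frac{\mu^2C_2}M\sum_kb_k(r)\Theta_k(z)\Big).
\end{align*}
Let $\rho$ be given by \eqref{rho}. In the rest of this step the constants multiplying powers of $E$ may depend on $C_1$, $\eps_1$ and $C_2$. The total mass of the logarithmic wells is
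\begin{equation*}
\nu N\lesssim EM^{\mu-2+\kappa/2}=EM^{-3\mu}.
\end{equation*}
Together with Lemma \ref{lem:wells}(d), this gives the bound for $\rho-\rho_t$.

Since $a_Q^2\leq\delta^2N_Q$, on $\supp b_k$ we have
\begin{equation}\label{tail}
T_k\lesssim M^\mu\delta^2\sum_j\lambda_jD_j^{-3}.
\end{equation}
For large $C_2$, the first half of (W1) now follows from \eqref{kernels} and Lemma \ref{lem:wells}(b). Next put
\begin{equation*}
u_k=\frac{C_2}M\big(|\theta_k|+2^{-k}|\nabla\theta_k|\big)\lesssim\min\Big(E^{1/2},\frac{C_2}M4^{-k}\Theta_k\Big).
\end{equation*}
Let $\sigma^2$ be a large constant times the sum, over $z=x$ and $z=y$, of
\begin{equation*}
(rt)^2+\nu\sum_j(r/D_j)^2+\sum_kb_k^{2/3}u_k .
\end{equation*}
Derivatives of $\log(\lambda_j+D_j)$ of order $i\geq1$ in $(z,r)$ are $O(D_j^{-i})$. Also $(\nu\sum r/D_j)^2\leq\nu N\cdot\nu\sum(r/D_j)^2$, and $|\partial^ib_k|\lesssim b_k^{2/3}$ for $i\leq3$. With Lemma \ref{lem:wells}(c), these facts give (W2) and the second half of (W1).

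The condition $\sigma^3\leq\eps\hg$ follows from
\begin{gather*}
(rt)^3\leq2t^{-1}r^2t,\qquad b_ku_k^{3/2}\lesssim E^{1/4}\gamma,\\
\Big(\nu\sum(r/D_j)^2\Big)^{3/2}\leq(\nu N)^{1/2}\,\nu\sum(r/D_j)^3 .
\end{gather*}
Clearly $\sigma\leq\eps$. The bound $\hg\leq\eps M$ follows from Lemma \ref{lem:wells}(d) and \eqref{tail}.

For (W4), derivatives in $z$ contribute $O(M/C_1+1)\gamma$. When $\partial$ falls on $b_k$, we use $|\partial b_k|\lesssim M^{1/4}b_k+M^{-2}$, the bound $\Theta_k\lesssim M^2T_k$, and \eqref{tail}. Such terms are $O(M^{1/4})\gamma$. Hence (W4) holds when $C_1$ and $M_0$ are large, and so does (W5).

\medskip\noindent\emph{Step 3}.
Let $2^kr\in[\frac12,2]$. We claim that the function in parentheses in \eqref{rozenblum} is at most $CC_2^{-1}Mr^{-2}\gamma(\,\cdot\,,r)$. By bounded overlap it is enough to check each term. For the term $M$ take $t\geq C_2$. For the balls with $\ell_j>2^{-k}$ use the second term of $\gamma$. For the remaining terms use Lemma \ref{lem:wells}(a).

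Thus \eqref{cost} is at most $CC_1^2(\eps_1^2+C_2^{-1})$ times the left side of \eqref{flat}, and it can be absorbed.
\end{proof}

\section{Continuation of kernels}

In this section and the next, $L_1$ and $L_2$ are drift operators in a ball $D$ centered at $z_0$. The set $U$ is the intersection of $D$ with an open ball having $z_0$ on its boundary. We are given a bisolution $K_0$ on the \emph{cross}
\begin{equation*}
\mathcal X=\big((D\times U)\cup(U\times D)\big)\smallsetminus\{x=y\}.
\end{equation*}
A bisolution on an open set $O\subseteq(D\times D)\smallsetminus\{x=y\}$ is called \emph{mixed} if it equals $K_0$ on $O\cap\mathcal X$.

\begin{prop}\label{prop:continuation}
There are a ball $D_0$ centered at $z_0$ and a mixed bisolution $K$ on $(D_0\times D_0)\smallsetminus\{x=y\}$.
\end{prop}

For smooth coefficients, continuation results of this kind are proved in \cite{OAI1,CJLT1} by expansions in doubly orthogonal bases. We use Proposition \ref{prop:one} directly.

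Call a smooth function $\rho(x,y)$ \emph{admissible} at $(x_0,y_0)$ if both partial gradients are nonzero there, and if there are Carleman weights $\psi_1,\psi_2$ vanishing at $x_0,y_0$ such that near this point
\begin{equation*}
\psi_1(x)+\psi_2(y)>0\quad\Longrightarrow\quad\rho(x,y)>\rho(x_0,y_0).
\end{equation*}
This notion is M\"obius invariant. By Taylor's formula, such weights exist if $\rho''>Q_1\oplus Q_2$ on $\ker d\rho$ at the point, for some forms with $\trt Q_j>0$.

\begin{lemma}\label{lem:lewy}
If $\rho$ is admissible at $(x_0,y_0)$, then any bisolution $K$ defined on $\{\rho>\rho(x_0,y_0)\}$ near this point extends to a bisolution in a full neighborhood of it.
\end{lemma}
\begin{proof}
Subtract small multiples of $|x-x_0|^2$ and $|y-y_0|^2$ from the weights, and put $\Psi=\psi_1+\psi_2$. On a small product of balls $B_1\times B_2$, the function $K$ is then defined near $\{\Psi\geq0\}\smallsetminus\{(x_0,y_0)\}$.

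Let $\chi\in C_c^\infty(B_1\times B_2)$ equal $1$ near $(x_0,y_0)$. For some $\eps>0$, $K$ is defined near $\supp\nabla\chi\cap\{\Psi\geq-3\eps\}$. Let $\zeta$ be a cutoff on $\R$ which is supported in $(-3\eps,\infty)$ and equals $1$ on $[-2\eps,\infty)$. Put
\begin{equation*}
f_j=[L_j,\chi](\zeta(\Psi)K),\qquad g=L_2f_1-L_1f_2 .
\end{equation*}
Since $L_1$ and $L_2$ commute, $g\in L^2$ is supported in $\{\Psi\leq-2\eps\}$.

Write $\|v\|_\tau=\|e^{\tau\Psi}v\|_{L^2}$. Let $\Pi_\tau$ be the orthogonal projection of $L^2(B_1,e^{2\tau\psi_1}dx)$ onto the closed subspace $L_1H^2_0(B_1)$, acting in $x$. Define $K_\tau\in H^2_0(B_1)\otimes H^2_0(B_2)$ by $L_1K_\tau=\Pi_\tau f_1$. Then
\begin{equation*}
L_2(1-\Pi_\tau)f_1=(1-\Pi_\tau)g,\qquad L_1(L_2K_\tau-f_2)=\Pi_\tau g .
\end{equation*}
Proposition \ref{prop:one}, applied in $y$ and in $x$ respectively, gives
\begin{equation*}
\|L_jK_\tau-f_j\|_\tau\leq e^{-2\eps\tau+o(\tau)},\qquad j=1,2 .
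\end{equation*}
Applying it once more in $x$ gives the same bound for $\|K_{\tau+1}-K_\tau\|_\tau$. So as $\tau\to\infty$ through the integers, $K_\tau$ converges in $L^2(\{\Psi>-\eps\})$. The limit is a bisolution near $(x_0,y_0)$, where $f_j=0$.

For $d>0$, let $K^d$ be the product of $\chi K$ with a cutoff which vanishes near $\{\Psi\leq0\}$ and equals $1$ on $\{\Psi\geq d\}$. Then $L_1K^d-f_1$ is supported in $\{\Psi\leq d\}$, so $\|K_\tau-K^d\|_\tau\leq e^{d\tau+o(\tau)}$. Hence the limit equals $\chi K$ on $\{\Psi>0\}$. Unique continuation finishes the proof.
\end{proof}

\begin{lemma}\label{lem:slide}
Let $O'\subseteq O\subseteq(D\times D)\smallsetminus\{x=y\}$ be open sets with $O\cap\mathcal X\subseteq O'$, and let $\rho$ be smooth on $O$. Suppose that $\{\rho\geq c\}\smallsetminus O'$ is compact and that $\rho$ is admissible on it. Suppose also that for each $c'\geq c$, every component of $O'\cap\{\rho>c'\}$ meets $\mathcal X$. Then a mixed bisolution on $O'$ extends to one on $O'\cup\{\rho>c\}$.
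\end{lemma}
\begin{proof}
For $c'\geq c$ every component of $\{\rho>c'\}$ meets $O'$, since otherwise $\rho$ would have a critical point in the compact set. So an extension to $O'\cup\{\rho>c'\}$ is unique. It exists for large $c'$, and hence also for the infimum $c_*$ of those $c'\geq c$ for which it exists.

Suppose $c_*>c$. Let $\mathcal C$ be a compact neighborhood of $\{\rho=c_*\}\smallsetminus O'$ on which both partial gradients of $\rho$ are nonzero. By Lemma \ref{lem:lewy} the bisolution extends from $\{\rho>c_*\}$ across each point of $\mathcal C\cap\{\rho=c_*\}$. By unique continuation these extensions fit together in a neighborhood of that set, and near $\partial\mathcal C\cap\{\rho=c_*\}$ they agree with the given function. Using the given function outside $\mathcal C$, we get a bisolution on $\{\rho>c_*-\eps\}$ for some small $\eps>0$.

This bisolution is mixed. Indeed, a new point with $y\in U$ is joined to $\{\rho>c_*\}$ by a short segment on which only $x$ varies, and similarly if $x\in U$. By the assumption on components, it agrees with the given function on $O'\cap\{\rho>c_*-\eps\}$. This contradicts the choice of $c_*$.
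\end{proof}

\begin{lemma}\label{lem:tube}
For large $t$, the function $\rho=\log r+t\varphi(y)$ is admissible at all points with $|y|\leq\frac14$ and $0<r\leq t^{-3}$.
\end{lemma}
\begin{proof}
Let $(x_0,y_0)$ be such a point, and put $\sigma=rt$ and $\gamma=r^2t$ there. Thus $\sigma^3\leq\gamma/t$ and $\gamma\leq\sigma^2$. Dilate so that $|x_0-y_0|=1$. Then $f=t\varphi$ satisfies $|\nabla f(y_0)|\approx\sigma$ and $f''=\gamma\,\mathrm{Id}$.

Choose $z_*$ so that, with $l=\log|\,\cdot-z_*|$, the function $F=f+2l$ has a critical point at $y_0$. Then $|y_0-z_*|\approx1/\sigma$. At $y_0$ we have $|F''|\lesssim\sigma^2$, and $\trt F''\geq2\gamma$ by \eqref{kernels}. Apply to both variables the inversion centered at $z_*$ which fixes $y_0$. Its differential at $y_0$ is orthogonal, so these properties of $F$ are preserved. In the new coordinates
\begin{equation*}
\rho=\log|x-y|+l(x)-l(y)+F(y)+\text{const},\qquad|\nabla^kl|\lesssim\sigma^k .
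\end{equation*}
If $\mathbf v=(\xi,\eta)\in\ker d\rho$, then $e\cdot(\xi-\eta)=O(\sigma|\xi-\eta|+\sigma^2|\mathbf v|)$. Therefore
\begin{align*}
\rho''(\mathbf v,\mathbf v)&\geq\tfrac12|\xi-\eta|^2+F''(\eta,\eta)-C\sigma^3|\mathbf v|^2\\
&\geq\tfrac12F''(\xi,\xi)+\tfrac12F''(\eta,\eta)-C'\sigma^3|\mathbf v|^2 .
\end{align*}
We may take $Q_1=Q_2=\frac12F''-\frac14\gamma\,\mathrm{Id}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:continuation}]
Let $\Sigma=\{z_n\geq|z|^2\}$, the closed ball with diameter $[0,e_n]$. There is a M\"obius transformation which takes $z_0$ to $0$, and the ball defining $U$ to the complement of $\Sigma$. We compose it with one which preserves $\Sigma$, fixes $0$, and attracts all other points towards $e_n$. In this way, for any given $\delta>0$, we arrange that the image of $D$ contains the closure of $\{\delta<|z-e_n|<4\}$.

We work in this shell, in which $U$ becomes the complement of $\Sigma$. The transformed equations are again drift equations with drifts in $L^p$. Fix a small $\delta'>0$. The number $\delta\ll\delta'$ will be chosen in Step 1, independently of the coefficients.

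\medskip\noindent\emph{Step 1}.
Let $\mathcal Y=\{\delta'<|y-e_n|<4\}$. We construct a mixed bisolution on $\mathcal A\times\mathcal Y$, where $\mathcal A$ is a thin shell around the sphere $|x-e_n|=2\delta$.

Write $x=e_n+\delta x'$, and note that $x\in U$ when $x'_n>0$. Given $x_0'$ with $|x_0'|=2$, choose a unit vector $v$ with $v_n>0$ and $x_0'\neq-2v$. On $1<|x'|<3$ consider
\begin{equation*}
g=v\cdot x'/|x'|-3(|x'|-2)^2 .
\end{equation*}
If $-1<g_0<g(x_0')$, the set $\{g\geq g_0\}$ is compact, and $2v$ is the only critical point of $g$ in it. So for large $\Lambda$, the function $\psi_1=e^{\Lambda g}-e^{\Lambda g_0}$ is a Carleman weight on $\{\psi_1\geq0,\ x'_n\leq0\}$. Finitely many sets $\{\psi_1>c_0\}$, with $c_0>0$, cover the sphere. None of these choices depends on $\delta$.

The function $\psi_2=c_1\beta^{-1}\big((|y-e_n|/4)^\beta-1\big)$ is a negative Carleman weight on $0<|y-e_n|<4$, for any $c_1,\beta>0$. It decreases to $c_1\log(|y-e_n|/4)$ as $\beta\to0$. Choose $c_1$ so that $\psi_2>-c_0$ on $\mathcal Y$. Then choose $\delta$ and $\beta$ so that $\psi_2<-\max\psi_1$ for $|y-e_n|\leq5\delta$.

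Now Lemma \ref{lem:slide} applies with $\rho=\psi_1+\psi_2$, $c=0$,
\begin{equation*}
O=\{1<|x'|<3\}\times\{4\delta<|y-e_n|<4\},\qquad O'=O\cap\mathcal X .
\end{equation*}
The finitely many extensions agree on overlaps in $\mathcal A\times\mathcal Y$, because $\mathcal Y$ is connected and meets $U$. In the same way we get a mixed bisolution on $\mathcal Y\times\mathcal A$.

\medskip\noindent\emph{Step 2}.
Let $O$ be the set of pairs of distinct points of $\{2\delta<|z-e_n|<4\}$, and let $O'$ be its intersection with $\mathcal X\cup(\mathcal A\times\mathcal Y)\cup(\mathcal Y\times\mathcal A)$. Take
\begin{equation*}
\rho=r^2+\delta'^2(|x|^2+|y|^2),\qquad c=11\delta'^2 .
\end{equation*}
On $\{\rho\geq c\}\cap(\Sigma\times\Sigma)$ we have $r\geq3\delta'$. Hence $\{\rho\geq c\}\smallsetminus O'$ is compact. On this set $\rho$ is strictly convex with nonzero partial gradients, so it is admissible.

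A point of $(\mathcal A\times\mathcal Y)\cap(\Sigma\times\Sigma)$ with $\rho>c$ is joined to $\mathcal X$ within $O'$ by moving $y$ straight away from $x$, and $\rho$ increases on the way. The same is true with $x$ and $y$ exchanged. Lemma \ref{lem:slide} gives a mixed bisolution on $O\cap\{r>4\delta'\}$.

\medskip\noindent\emph{Step 3}.
Put $r_j=2^{2-j}\delta'$, $t_j=r_j^{-1/3}$, $a_0=1/400$ and $a_{j+1}=a_j-2/t_j$. If $\delta'$ is small, then $a_j\geq a_0/2$ for all $j$. Let
\begin{equation*}
O_j=\{|y|<\tfrac1{10},\ \varphi(y)>-a_j,\ 0<r<\tfrac14\},\qquad O_j'=O_j\cap(\mathcal X\cup\{r>r_j\}).
\end{equation*}
Suppose that we have a mixed bisolution on $O_j'$, as we do for $j=0$. Take $\rho=\log r+t_j(\varphi(y)+a_j)$ and $c=\log(2r_j)$.

On $\{\rho\geq c\}\smallsetminus O_j'$ we have $r\leq r_j$, $y\in\Sigma$ and $\varphi(y)\geq-a_j+t_j^{-1}\log2$. Since $\varphi\leq-|y|^2/2$ on $\Sigma$, this set is compact, and $\rho$ is admissible on it by Lemma \ref{lem:tube}. For fixed $y$, the slices of $O_j\cap\{r>r_j,\ \rho>c'\}$ are shells of outer radius $\frac14$, and they meet $U$. So Lemma \ref{lem:slide} applies. It gives a mixed bisolution on $O'_{j+1}$, because $2e^{-2}<\frac12$. Letting $j\to\infty$ proves the proposition.
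\end{proof}

\section{Growth at the diagonal}

For the Newtonian kernel, the integral of $|K|^2$ over $s<|x-y|<2s$, with $y$ in a bounded set, has size $s^{4-n}$. For its derivatives the size is $s^{2-n}$. The next result therefore excludes dipoles and all stronger singularities.

\begin{prop}\label{prop:growth}
Suppose that for every compact $\mathcal C\subseteq U$ and all small $s$,
\begin{equation}\label{known}
\int_{\mathcal C}\int_{s<r<2s}|K_0|^2\,dx\,dy\lesssim s^{7/2-n}.
\end{equation}
Then there is a ball $D_1$ centered at $z_0$ such that the bisolution in Proposition \ref{prop:continuation} satisfies, for all small $s$,
\begin{equation}\label{growth}
\int_{D_1}\int_{s<r<2s}|K|^2\,dx\,dy\lesssim s^{3-n}.
\end{equation}
\end{prop}
\begin{proof}
Both estimates are unaffected by the M\"obius transformation in Section 5, so we keep those coordinates. Let $\Sigma_b=\{y_n+b>|y|^2\}$. On $\Sigma_b$ we have $\varphi<b-|y|^2/2$. For $b>0$, the part of $\overline\Sigma_{3b}\smallsetminus\Sigma_{b/2}$ near the origin is relatively compact in $U$, so \eqref{known} applies there. We use the cutoff
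\begin{equation*}
\chi=\chi_1(y)\chi_2(t^3r),
\end{equation*}
where $\chi_1\in C_c^\infty(\Sigma_{2b})$ equals $1$ on $\Sigma_b$, and $\chi_2$ equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.

\medskip\noindent\emph{Step 1}.
Fix a small ball $B$ about $0$, so that $K$ is defined off the diagonal near $\overline B\times\overline B$ and Proposition \ref{prop:two} applies with $C_0=25$. Fix $a_0,b,s_0>0$ so small that $\Sigma_{3b}\cap\{\varphi>-a_0\}$ and its $2s_0$-neighborhood lie in $B$. Let $\mathcal N(a,s)$ be the logarithm of $2$ plus the $L^2$ norm of $K$ over
\begin{equation*}
\{y\in\Sigma_{3b},\ \varphi(y)>-a,\ s<r<s_0\}.
\end{equation*}
We claim that for large $t$, and for $t^{-1/2}\leq\delta$ and $3\delta<a\leq a_0$,
\begin{equation}\label{step}
\mathcal N(a-3\delta,e^{-\delta t})\leq\mathcal N(a,t^{-4})+C\delta^{-1/\mu}t .
\end{equation}

Put $\varrho=\rho_t+2t(a-2\delta)$. We work on $\supp\chi\cap\{\varrho>-\delta t\}$. There $\varphi(y)>-a+\delta$, $r\geq e^{-t}$ and $\varrho<t$. By interior estimates and \eqref{known}, the $L^2$ norms of $L_j(\chi K)$ on this set are at most $A=\exp(Ct+\mathcal N(a,t^{-4}))$.

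For $i\geq1$ let $M_i=2^i(C'/\delta)^{1/\mu}$ and $h_i=100\,tM_i^{-\mu}$. For large $C'$ we have $\sum_{i\geq1}h_i\leq\delta t/2$. Put $h_0=c_0=t$ and $c_{i+1}=c_i-h_i$, so that $c_1=0$. The numbers
\begin{equation*}
E_i=A^2+\iint_{\varrho>c_i}|\chi K|^2
\end{equation*}
form a bounded sequence, and $E_0=A^2$.

Fix $i\geq1$. Let $\zeta(\varrho)$ be a cutoff which equals $1$ on $[c_i-h_i/2,\,c_{i-1}+h_i]$ and is supported in $[c_i-3h_i/4,\,c_{i-1}+2h_i]$. Apply \eqref{two} with $M=M_i$ to $\zeta\chi K$, using the weight
\begin{equation*}
\omega=(e^{-Mv}+e^{-25Mv})^{-1},\qquad v=(\rho-\rho_t)+\varrho-c_i .
\end{equation*}
Here $v$ differs from $\rho$ by a constant, and $|\rho-\rho_t|\leq h_i/100$. Hence
\begin{gather*}
\omega\geq\tfrac12e^{-Mh_i/4}\ \text{ if }\varrho\geq c_i,\qquad\omega\leq e^{-49Mh_i/4}\ \text{ if }\varrho\leq c_i-h_i/2,\\
\omega\leq e^{3.01Mh_{i-1}}\ \text{ on }\supp\zeta .
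\end{gather*}
By interior estimates, the squared $L^2$ norms of the commutators with $\zeta$ at the lower and upper ends are at most $e^{Ct}M^C$ times $E_{i+1}$ and $E_{i-1}$ respectively. The factor $e^{Ct}M^C$ is at most $e^{Mh_i/2}$ if $C'$ is large. We conclude that
\begin{equation*}
E_i\leq e^{-11M_ih_i}E_{i+1}+e^{4M_ih_{i-1}}E_{i-1}.
\end{equation*}
If $E_i>2e^{4M_ih_{i-1}}E_{i-1}$ for some $i$, then
\begin{equation*}
E_{i+1}\geq\tfrac12e^{11M_ih_i}E_i>2e^{4M_{i+1}h_i}E_i ,
\end{equation*}
and by induction the sequence is unbounded. Therefore $E_1\leq2e^{4M_1t}A^2$.

We have $\varrho>0$ when $\varphi(y)>-a+3\delta$ and $e^{-\delta t}<r<t^{-3}$. The part of the region in \eqref{step} where $\chi\neq1$ is controlled by \eqref{known} and by $\mathcal N(a,t^{-4})$. This proves \eqref{step}.

\medskip\noindent\emph{Step 2}.
We show that $K$ grows at most polynomially. Given a large $t_1$, put $\delta_1=a_0/12$ and
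\begin{equation*}
t_{i+1}=(4\log t_i)^2,\qquad\delta_{i+1}=t_{i+1}^{-1/2},
\end{equation*}
so that $e^{-\delta_{i+1}t_{i+1}}=t_i^{-4}$. Stop at the last $t_i$ which exceeds a large fixed number $t_*$. This last term is bounded in terms of $t_*$. Moreover $\sum_{i\geq2}\delta_i\lesssim t_*^{-1/2}$, and $\sum_i\delta_i^{-1/\mu}t_i\lesssim t_1$. Iterating \eqref{step} gives $\mathcal N(a_0/2,e^{-\delta_1t_1})\lesssim t_1$.

Thus, for some $m$, the $L^2$ norm of $K$ over $\{s<r<s_0\}$ is $O(s^{-m})$ when $y$ ranges over a fixed neighborhood of $0$.

\medskip\noindent\emph{Step 3}.
Let $M'=2m+n+10$. Shrink $B$ so that this bound holds in $B$, and so that Proposition \ref{prop:two} applies with $M=3/2$ and $C_0=M'$. Choose new small numbers $a$ and $b$ with
\begin{equation*}
(a+4b)(n-\tfrac32)<(a-2b)(n-1).
\end{equation*}
Let $\chi_3(y)$ equal $1$ for $\varphi\geq-a$ and $0$ for $\varphi\leq-2a$. Apply \eqref{two} to $\chi\chi_3K$ with
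\begin{equation*}
\omega=(e^{-3v/2}+e^{-M'v})^{-1},\qquad v=\rho_t+ta .
\end{equation*}
This is allowed: we first cut off near $r=0$, and the resulting error tends to zero by Step 2.

Let $s_*=e^{-t(a+4b)}$. On the support we have $\omega\lesssim\min\big((r/s_*)^{3/2},(r/s_*)^{M'}\big)$. There are three contributions to the right side of \eqref{two}. On $\supp\nabla\chi_3$ we have $\omega\leq r^{M'}$, which gives $O(1)$. Derivatives of $\chi_2$ give $O(t^Cs_*^{-3/2})$. By \eqref{known} and interior estimates, derivatives of $\chi_1$ give at most
\begin{equation*}
C\sum_{s\text{ dyadic},\,s\leq1}\min\big((s/s_*)^{3/2},(s/s_*)^{M'}\big)s^{3/2-n}\lesssim t\,s_*^{3/2-n}.
\end{equation*}
Now let $s=e^{-t(a-2b)}$. If $y\in\Sigma_b$, $\varphi(y)>-b$ and $s<r<2s$, then $\omega\gtrsim1$ and the cutoffs equal $1$. So the integral of $|K|^2$ over this set is at most $Cs^2t^Cs_*^{3/2-n}\lesssim s^{3-n}$. Since $t$ is any large number, \eqref{growth} follows.
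\end{proof}

\section{Determining a magnetic field}

We prove a statement for the whole class $\mathcal P$. The DN map of the operator \eqref{classP} is defined by the form
\begin{equation*}
\int_\Omega\nabla u\cdot\nabla v+(A\cdot\nabla u)v-uB\cdot\nabla v+Vuv\,dx .
\end{equation*}

\begin{thm}\label{thm:general}
Let $P_1,P_2\in\mathcal P$ have uniquely solvable Dirichlet problems in $\Omega$, and suppose that their DN maps agree on $\Gamma$. Extend the lower order coefficients by zero. Then there are a connected open set $\tilde\Omega\supseteq\Omega$, a ball $U_0\subseteq\tilde\Omega\smallsetminus\overline\Omega$, and a gauge $g$ on $\tilde\Omega$, such that $g=1$ on $U_0$ and $P_2=gP_1g^{-1}$ in $\tilde\Omega$.
\end{thm}

Theorem \ref{thm:magnetic} follows at once. Indeed, $e^hH_{W,V}e^{-h}=H_{W+i\nabla h,V}$, and the differential operator $H_{W,V}$ determines $W$ and $V$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
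The proof has six steps.

\medskip\noindent\emph{Step 1}.
Let $\tilde\Omega$ be the union of $\Omega$ and a small ball, centered on $\Gamma$, whose closure meets $\partial\Omega$ only in $\Gamma$. If the ball is small enough, $P_j\colon H^1_0(\tilde\Omega)\to H^{-1}(\tilde\Omega)$ has an inverse $G_j$. Otherwise the Fredholm alternative would give null solutions of unit $L^2$ norm for a sequence of shrinking balls. By G\aa rding's inequality a subsequence would converge to a nonzero null solution in $H^1_0(\Omega)$.

Let $U_0$ be a ball in $\tilde\Omega\smallsetminus\overline\Omega$, and let $f\in C_c^\infty(U_0)$. The trace of $G_1f$ on $\partial\Omega$ is supported in $\Gamma$. Replace $G_1f$ inside $\Omega$ by the solution for $P_2$ with the same trace. Since the DN maps agree on $\Gamma$, the new function solves $P_2u=f$ in $\tilde\Omega$. Thus $G_2f=G_1f$ in $U_0$.

\medskip\noindent\emph{Step 2}.
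Call a connected open set $\mathcal U$, with $U_0\subseteq\mathcal U\subseteq\tilde\Omega$, \emph{matched} if it carries a gauge $g$ with $g=1$ on $U_0$ and $P_2=gP_1g^{-1}$. The ball $U_0$ is matched. On a matched set, unique continuation gives
\begin{equation}\label{matched}
G_2f=gG_1f,\qquad f\in C_c^\infty(U_0).
\end{equation}
For $\phi\in C_c^\infty(\mathcal U)$, the function $gG_2^t\phi-G_1^t(g\phi)$ solves the equation for $P_1^t$ in $\mathcal U$. It vanishes in $U_0$ by \eqref{matched}. Hence
\begin{equation}\label{green}
G_2g=gG_1\qquad\text{as kernels on }\mathcal U\times\mathcal U .
\end{equation}

Fix $f_0$ supported in a closed ball $B_0\subseteq U_0$, with $\int f_0\neq0$. Since $P_1=-\Delta$ in $U_0$, the function $G_1f_0$ is not supported in $B_0$. So it does not vanish on any nonempty open subset of $\tilde\Omega\smallsetminus B_0$. By \eqref{gauge}, two gauges which conjugate $P_1$ to $P_2$ have locally constant ratio. If both satisfy \eqref{matched} for $f=f_0$, they therefore coincide outside $B_0$.

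It follows that the union $\mathcal U$ of all matched sets is matched. Suppose that $\mathcal U\neq\tilde\Omega$. Then some open ball in $\mathcal U$ has a point $z_0\in\tilde\Omega\cap\partial\mathcal U$ on its boundary. Let $D\subseteq\tilde\Omega\smallsetminus B_0$ be a small ball centered at $z_0$, and let $U$ be the intersection of the two balls.

\medskip\noindent\emph{Step 3}.
By Lemma \ref{lem:normal}, after conjugating $P_j$ and $G_j$ by gauges on $D$ and changing $g$ accordingly, we may assume that $L_1=P_1^t$ and $L_2=P_2$ are drift operators in $D$. Gauges lie in $L^q_{\rm loc}$ for every $q<\infty$. Hence $gG_1$ and $G_2g$ are locally bounded from $L^a$ to $L^b$ whenever $a>\frac{2n}{n+2}$ and $b<\frac{2n}{n-2}$.

Let $K_0(x,y)$ be the kernel of $gG_1$ when $y\in U$, and the kernel of $G_2g$ when $x\in U$. Here $x$ is the variable of integration. The two definitions agree by \eqref{green}. Away from the support of the source, both operators produce solutions for $L_2$, and their transposes produce solutions for $L_1$.

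Let $Q\ni x$ and $Q'\ni y$ be cubes of side comparable to $s$, with disjoint doubles. Choose $a<2<b$ as above with $n(1/a-1/b)=7/4$. By H\"older's inequality, the operator has norm $O(s^{7/4})$ from $L^2(Q)$ to $L^2(2Q')$. Solutions obey the interior $L^\infty$ estimate, so the kernel is a function and $\|K_0\|_{L^2(Q\times Q')}\lesssim s^{7/4}$. Thus $K_0$ is a bisolution on the cross. Summing over $O(s^{-n})$ pairs of cubes gives \eqref{known}.

Propositions \ref{prop:continuation} and \ref{prop:growth} now apply. After shrinking $D$, we have a mixed bisolution $K$ on $(D\times D)\smallsetminus\{x=y\}$ which satisfies \eqref{growth}.

\medskip\noindent\emph{Step 4}.
If $P_1u=0$ near $y\in D$, define
\begin{equation*}
\mathcal Tu(y)=\int u(x)\,L_1\big((1-\chi)K(\,\cdot\,,y)\big)(x)\,dx,
\end{equation*}
where $\chi$ is a cutoff with small support which equals $1$ near $y$. The result does not depend on $\chi$, because $L_1=P_1^t$. Keeping $\chi$ fixed while $y$ varies, we see that $L_2\mathcal Tu=0$.

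We have $\mathcal Tu=gu$ in $U$. To see this, let $\phi\in C_c^\infty(U)$ be supported in the interior of $\{\chi=1\}$, and put $v=G_1^t(g\phi)$. Then
\begin{equation*}
\int\phi\,\mathcal Tu=\int u\,L_1((1-\chi)v)=\int u\,\big(g\phi-L_1(\chi v)\big)=\int\phi\,gu .
\end{equation*}

Now take $\chi=\chi_0((x-y)/s)$ for a fixed cutoff $\chi_0$, and let $k_s(x,y)=L_1((1-\chi)K)$. By \eqref{growth} and interior estimates, $\|k_s\|_{L^2}\lesssim s^{-2+(3-n)/2}$. Since $u\in H^1_{\rm loc}$, the $L^2$ norm of $u(x)-u(y)$ over $\supp k_s$ is locally $O(s^{1+n/2})$. With $g_s(y)=\int k_s(x,y)\,dx$ we obtain, locally,
\begin{equation*}
\|\mathcal Tu-g_su\|_{L^1}\lesssim s^{1/2}.
\end{equation*}
By Lemma \ref{lem:normal} we may assume that some gauge $u_0$ solves $P_1u_0=0$ in $D$. Then $g_s$ converges locally in measure to $\tilde g=\mathcal Tu_0/u_0$. Hence $\mathcal Tu=\tilde gu$ for every local solution $u$, and $\tilde g=g$ in $U$.

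\medskip\noindent\emph{Step 5}.
We show that $\tilde g$ is a gauge and that $P_2=\tilde gP_1\tilde g^{-1}$ in $D$. Let $\phi=\mathcal Tu_0$. It solves $L_2\phi=0$, so it is continuous, and it is not identically zero. Write
\begin{equation*}
L_0=u_0^{-1}P_1u_0=-\Delta+Z_0\cdot\nabla,\qquad Y=\tfrac12(Z_2-Z_0)\in L^p .
\end{equation*}
If $L_0v=0$ on a ball in $D$, then $\phi v=\mathcal T(u_0v)$ solves $L_2(\phi v)=0$. This says that $(\nabla\phi-\phi Y)\cdot\nabla v=0$.

On a small ball, let $v_1,\dots,v_n$ be the solutions with boundary values $x_1,\dots,x_n$. The mean of $|\nabla v_k-e_k|^2$ over the ball tends to zero with the radius. So the $\nabla v_k$ are linearly independent on at least half of the ball, and $\nabla\phi=\phi Y$ there. By the Lebesgue density theorem, $\nabla\phi=\phi Y$ almost everywhere.

The functions $\log(|\phi|^2+\eps)$ have gradients bounded by $2|Y|$, and they are uniformly bounded near a point where $\phi\neq0$. By the Poincar\'e inequality, $\phi\neq0$ almost everywhere. Hence the one-forms $\bar\phi\,d\phi/(|\phi|^2+\eps)$ converge to $Y$ in $L^2$ as $\eps\to0$. Their exterior derivatives $\eps\,d\bar\phi\wedge d\phi/(|\phi|^2+\eps)^2$ are bounded by $C|Y|^2$ and tend to zero almost everywhere.

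Thus $dY=0$, and $Y=\nabla h$ with $h\in W^{1,p}$. The function $\phi e^{-h}$ is a nonzero constant, so $\phi$ is a gauge. Since $L_2\phi=0$,
\begin{equation*}
\phi^{-1}L_2\phi=-\Delta+(Z_2-2Y)\cdot\nabla=L_0,
\end{equation*}
which proves the claim.

\medskip\noindent\emph{Step 6}.
Undo the conjugations made in Step 3. The function $G_2f_0-\tilde gG_1f_0$ solves the equation for $P_2$ in $D$ and vanishes in $U$, so it vanishes in $D$. By Step 2, $\tilde g=g$ on all of $D\cap\mathcal U$. Then $\mathcal U\cup D$ is matched, which is impossible since $z_0\notin\mathcal U$. Hence $\mathcal U=\tilde\Omega$.
\end{proof}

\section{Determining a convection term}

It remains to remove the gauge when both operators annihilate constants.

\begin{proof}[Proof of Theorem \ref{thm:convection}]
Apply Theorem \ref{thm:general} to $P_j=-\Delta+2W_j\cdot\nabla$. Since $P_11=P_21=0$ and $P_2=gP_1g^{-1}$, we have $P_2(g-1)=0$ in $\tilde\Omega$. The function $g-1$ vanishes on $U_0$, so $g=1$ by unique continuation. Thus $P_1=P_2$, and $W_1=W_2$.
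\end{proof}

\end{document}
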